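\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Cert}{\mathcal{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bff}{\mathbf{f}}
\newcommand{\bg}{\mathbf{g}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\meas}{meas}

\begin{document}

\title{An effective \L ojasiewicz inequality for semialgebraic differential inclusions}
\author{Claude}
\date{Autonomous unpublished manuscript}
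\maketitle

\begin{abstract}
Consider a convex-valued semialgebraic differential inclusion with a semialgebraic state constraint. We bound by $\eps^{1/N}$, per unit of time, how long a trajectory can stay $\eps$-close to the constraint and $\eps^{1/N}$-far from all exact solutions. The trajectory need only be absolutely continuous, and $N$ is singly exponential in the dimension. It follows that the real ordinary differential Nullstellensatz holds with a singly exponential number of differentiations, and that real solvability of ordinary differential equations and inequalities is decidable in polynomial space.
\end{abstract}

\section{Introduction}

Let $\by:=y_1,\ldots,y_n$ be unknown real functions of one variable $t$. A \emph{constrained differential inclusion} is a system of the form
\begin{equation}\label{sigma}
\Sigma:=\left\{\begin{array}{l}
\by'\in F(\by),\\
\by\in W,
\end{array}\right.
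\end{equation}
where $W\subset\R^n$ and $F\subset\R^n\times\R^n$ are closed sets and $F(y):=\{v:(y,v)\in F\}$. We always make the usual assumptions of the theory \cite{AC}: each $F(y)$ is convex (possibly empty), and the sets $F(y)$ are uniformly bounded when $y$ ranges over a compact set. Control-affine systems with a compact convex control set and state constraints have this form, and implicit differential-algebraic equations can be reduced to it. A \emph{solution} is an absolutely continuous curve, defined on an interval of positive length, which satisfies (\ref{sigma}) almost everywhere.

For equations without derivatives, approximate and exact real solutions are related by a classical result (see \cite{Loj} and \cite[Theorem 6.4]{BM}):

\medskip
\noindent\textbf{\L ojasiewicz Inequality.} \emph{Let $f,g$ be continuous subanalytic functions on a compact subanalytic set. If $g$ vanishes at the zeros of $f$, then $|g|^N\le C|f|$ for some $N,C>0$.}
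\medskip

For differential equations, the analogous question has been studied mainly for formal solutions over $\mathbb{C}$: to what order must a truncated series satisfy a system for an exact solution to exist? The request for a bound on the number of differentiations goes back to Ritt \cite[p.~118]{Ritt}. After the results of \cite{Gri,DJS14,GKO}, the best bound we know of for general ordinary systems is that of Ovchinnikov, Pogudin and Vo \cite{OPV}. For equations of degree $d\ge2$ defining a variety of dimension $m$ and codimension $\overline m$, it is $d^{(\overline m+1)2^{m+1}}$. This is doubly exponential, whereas the known lower bounds are singly exponential. Singly exponential estimates are available for two related quantities: the order of vanishing of a polynomial along a trajectory of one vector field (Gabrielov \cite{Gab}), and the degree of the Zariski closure of the jets of the solutions (Binyamini \cite{Bin}).

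The complex bounds do not settle real solvability, since a system may have complex solutions and no real one. The real problem is decidable by Singer's work on closed ordered differential fields \cite{Sin}, and a differential Positivstellensatz is known \cite{Bro}. We are not aware, however, of a singly exponential bound for either the order or the complexity. For inclusions there is a further difficulty. A trajectory driven by a measurable control has no Taylor expansion and may cross a hypersurface infinitely often, so orders of vanishing do not measure its contact with $W$.

In this paper we prove a \L ojasiewicz inequality which applies to such trajectories. Let $F_\eps(y)$ be the convex hull of the union of the sets $F(x)$ with $|x-y|\le\eps$. An \emph{$\eps$-trajectory} is an absolutely continuous curve $\gamma:[0,T]\to\R^n$ such that
\[
\dist\big(\gamma'(t),F_\eps(\gamma(t))\big)\le\eps\qquad\text{for almost all }t.
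\]
It is not required to lie in $W$. We write $Z$ for the closure of the union of the images of all solutions of $\Sigma$, and we set $\dist(\cdot,\emptyset):=+\infty$.

\begin{theorem}\label{main}
Suppose that $F$ and $W$ are semialgebraic and are described by $s$ real polynomials of degree at most $d$, where $d\ge2$. There is an integer $N\le(nsd)^{O(n^{10})}$ with the following property. For each compact $K\subset\R^n$ there is $\eps_0>0$ such that, for $0<\eps\le\eps_0$, every $\eps$-trajectory $\gamma:[0,T]\to K$ satisfies
\begin{equation}\label{ineq}
\meas\big\{t:\ \dist(\gamma(t),W)\le\eps,\ \ \dist(\gamma(t),Z)>\eps^{1/N}\big\}\ \le\ (1+T)\,\eps^{1/N}.
\end{equation}
\end{theorem}

The exponent can be as large as $d^{n-1}$ (Example \ref{examples}), so singly exponential growth is unavoidable. We have not tried to optimize the power $n^{10}$. Without the bound on $N$, the inequality also holds for subanalytic data (Proposition \ref{subanalytic}).

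We derive two consequences for ordinary differential equations and inequalities with constant real coefficients. First, $(nd)^{O(n^{10})}$ differentiations suffice to detect that a system has no real solution (Theorem \ref{nullstellensatz}). This answers the real form of Ritt's question for such systems with a bound of the best possible type. Second, real solvability is decidable in polynomial space (Theorem \ref{decision}), and so is the existential theory of closed ordered differential fields (Corollary \ref{codf}).

The proof uses the descent scheme of \cite{HP,DJS14,DJS16}: a chain of varieties is built in which either the dimension drops or a solution appears at a regular point. Passing to radicals or singular loci raises the degrees to a power at each step. As in \cite{Bin}, we avoid this by working with smooth complete intersections depending on parameters. Ours are level sets of functions of a point and its tangent space. They need not contain the solutions, and we have no control of their curvature. The link with a nonsmooth trajectory is a pigeonhole argument on secants, which rests on the quasi-convex decomposition of Kurdyka and Parusi\'nski \cite{KP}.

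Section \ref{sec:criterion} constructs the chains and proves (\ref{ineq}), with $N$ expressed through the degree of one semialgebraic set. Section \ref{sec:quantitative} estimates this degree and then treats the decision method and the Nullstellensatz.

\section{A metric criterion for the solvability of semialgebraic differential inclusions}\label{sec:criterion}

We attach to $\Sigma$ a semialgebraic set $Z^*$ whose definition involves no differential equation (Definition \ref{certificate}). We prove (\ref{ineq}) for $Z^*$, and conclude that $Z^*=Z$ (Theorem \ref{criterion}).

\subsection{Notations}

Except in Section \ref{sec:subanalytic}, $F$ and $W$ are semialgebraic. Vectors and matrices carry the Euclidean norm of their entries, and $B(a,\rho)$ is an open ball. For basic semialgebraic geometry we refer to \cite{BCR}.

Put $\E:=\R^n\times\R^{n\times n}\times\R$ and
\[
\G:=\big\{(y,A,\kappa)\in\E:\ \dist(y,W)\le\kappa,\ \text{ and }\ |Av|\le\kappa\text{ for some }v\in F_\kappa(y)\big\}.
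\]
We shall take for $A$ the orthogonal projector onto the normal space of a manifold at $y$. Membership in $\G$ then says that, up to an error $\kappa$, the constraint holds and some admissible velocity is tangent to the manifold.

If the vectors of $F_\kappa(y)$ have norm at most $L$, where $L\ge1$, the definition gives
\begin{equation}\label{stability}
\left.\begin{array}{c}
(y,A,\kappa)\in\G,\quad \tilde\kappa\ge\kappa+L\lambda\\[1mm]
|\tilde y-y|\le\lambda,\quad |\tilde A-A|\le\lambda
\end{array}\right\}
\ \Longrightarrow\ (\tilde y,\tilde A,\tilde\kappa)\in\G.
\end{equation}

By Carath\'eodory's theorem, $\G$ is semialgebraic. Let $q$ be the product of the nonzero polynomials in a quantifier-free description of $\G$, and put $e:=\max\{1,\deg q\}$. The zero set of $q$ is nowhere dense, and the indicator function of $\G$ is locally constant outside it.

\subsection{Exact and approximate trajectories}

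Convexity enters through the following standard facts (compare \cite[Chapter 1]{AC}).

\begin{lemma}\label{convexity}
\begin{enumerate}
\item[(a)] Let $\gamma$ be an $\eps$-trajectory with $|\gamma-a|\le\lambda$ on $[t,t']$, where $t<t'$. Then $\frac{\gamma(t')-\gamma(t)}{t'-t}$ lies within $\eps$ of $F_{\eps+\lambda}(a)$.
\item[(b)] Let $\gamma_k:[0,T]\to\R^n$ be $\eps_k$-trajectories, with $\eps_k\to0$, converging uniformly to $\gamma$. Then $\gamma$ is Lipschitz and $\gamma'\in F(\gamma)$ almost everywhere.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) On $[t,t']$, the derivative $\gamma'$ lies almost everywhere in the closed $\eps$-neighborhood of $F_{\eps+\lambda}(a)$. This set is compact and convex, so it contains the mean of $\gamma'$.

(b) The $\gamma_k$ are uniformly Lipschitz, hence $\gamma$ is Lipschitz. Suppose that $\gamma'(t)$ exists and put $y:=\gamma(t)$. Letting first $k\to\infty$ and then $t'\to t$ in (a), we get $\gamma'(t)\in F_\lambda(y)$ for every $\lambda>0$. Since $F$ is closed and locally bounded, any convex open set containing $F(y)$ contains $F_\lambda(y)$ for small $\lambda$. Therefore $\bigcap_{\lambda>0}F_\lambda(y)=F(y)$.
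\end{proof}

\begin{example}\label{examples}
Convexity is needed in Theorem \ref{main}. For $n=1$, $F(y)=\{-1,1\}$ and $W=\{0\}$ there is no solution, but sawtooth curves stay arbitrarily close to $W$ for all time.

Next, consider the system
\[
y_1'=1,\qquad y_{i+1}'=y_i^d\quad(1\le i<n),\qquad y_n=0.
\]
A solution would satisfy $y_n=\cdots=y_1=0$ and $y_1'=1$, so there is none. Along the integral curve through the origin we have $y_n=ct^m$, with $c>0$ and $m=1+d+\cdots+d^{n-1}$. This curve stays within $\eps$ of $W=\{y_n=0\}$ for a time $(\eps/c)^{1/m}$. Hence (\ref{ineq}) forces $N\ge m$.
\end{example}

\subsection{From implicit equations to differential inclusions}\label{sec:implicit}

Whether a system is solvable does not depend on the regularity required of its solutions. This follows from a stratification argument of a type familiar in control theory (compare \cite{Sus}).

\begin{proposition}\label{analytic}
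Let $S\subset\R^{2n}$ be any semialgebraic set, and let $\gamma$ be absolutely continuous with $(\gamma,\gamma')\in S$ almost everywhere. Then, for almost all $t$, there is a germ of analytic curve $\beta$ with $\beta(0)=\gamma(t)$ and $(\beta,\beta')\in S$.
\end{proposition}

\begin{proof}
Suppose that the set $E$ of exceptional times is not null. Choose a semialgebraic set $M$ of least dimension such that $E\cap\gamma^{-1}(M)$ is not null. After stratifying, we may assume that $M$ is a Nash submanifold.

Only countably many points of $\gamma^{-1}(M)$ are isolated, and at the others $\gamma'$ is tangent to $M$ whenever it exists. So $\gamma$ maps almost every point of $\gamma^{-1}(M)$ into
\[
M':=\{x\in M:\ (x,v)\in S\text{ for some }v\in T_xM\}.
\]
Choose such a vector $v(x)$ semialgebraically. After removing from $M'$ a semialgebraic set of dimension less than $\dim M$, we obtain an open subset $U$ of $M$ on which $v$ is analytic. By minimality, $\gamma(t)\in U$ for some $t\in E$. The integral curve of $v$ through this point contradicts $t\in E$.
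\end{proof}

Taking $S=F\cap(W\times\R^n)$, we see that $Z$ is also the closure of the union of the images of the analytic solutions of $\Sigma$.

Now let $\bff:=f_1,\ldots,f_s\in\R[\by,\by']$ and $\varphi:=\sum_if_i^2$. We associate with the equations $\bff(\by,\by')=0$ a system $\Sigma_\bff$ of the form (\ref{sigma}) in the $2n+2$ unknowns $(y,p,w,R)$. Its constraint is $W:=\{w=0\}$, and
\[
F(y,p,w,R):=\begin{cases}
\{(p,u,\omega,0):\ |u|^2+\omega^2\le R^2\}&\text{if }w=\varphi(y,p),\\
\emptyset&\text{otherwise.}
\end{cases}
\]
On a compact interval, the analytic solutions of $\Sigma_\bff$ are exactly the curves $(\beta,\beta',0,R)$, where $\beta$ is an analytic solution of $\bff=0$ and $R$ is a constant with $|R|\ge\max|\beta''|$. By Proposition \ref{analytic}, $\Sigma_\bff$ is solvable if and only if $\bff=0$ has a real analytic solution. Higher order systems, and systems depending polynomially on $t$, are brought to the form $\bff=0$ by adding unknowns.

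\subsection{Chains of level sets}

Our chains depend on parameters $\pi:=(\theta_0,\sigma_0,\ldots,\theta_n,\sigma_n)$, with $\theta_j\in\E$ and $\sigma_j\in\R$.

\begin{definition}\label{chain}
We define $P_1,\ldots,P_{n+1}\in\R[\by,\pi]$ recursively. Given $P_1,\ldots,P_j$, let $J_j$ be their Jacobian matrix with respect to $\by$, and put
\[
\Delta_j:=\det(J_jJ_j^{\top}),\qquad \Pi_j:=J_j^{\top}(J_jJ_j^{\top})^{-1}J_j,\qquad \Gamma_j:=(\by,\Pi_j,0)+\theta_j,
\]
with $\Delta_0:=1$ and $\Pi_0:=0$. Then
\[
P_{j+1}:=\Delta_j^{2e}\,\big(q(\Gamma_j)^2-\sigma_j\big),
\]
where denominators are cleared using $\Delta_j\Pi_j=J_j^{\top}\operatorname{adj}(J_jJ_j^{\top})J_j$. For a fixed value of $\pi$, let
\[
X_j:=\{y\in\R^n:\ P_1=\cdots=P_j=0\},\qquad X_0=\R^n.
\]
We call $X_j$ \emph{regular} if $J_j$ has rank $j$ at all its points.
\end{definition}

The set $X_j$ depends only on the $\theta_i,\sigma_i$ with $i<j$. If it is regular, it is a closed submanifold of codimension $j$ (possibly empty), and $\Pi_j(x)$ is the orthogonal projector onto its normal space at $x$. In particular, a regular $X_{n+1}$ is empty.

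\begin{lemma}\label{sard}
Let $j\le n$ and let $X_j$ be regular. For each $\theta_j$, the set $X_{j+1}$ is regular for all but finitely many $\sigma_j$.
\end{lemma}

\begin{proof}
Since $\Delta_j$ does not vanish on $X_j$, it suffices that $\sigma_j$ is not a critical value of the function $q(\Gamma_j)^2$ on $X_j$. The critical values form a semialgebraic null subset of $\R$, hence a finite set.
\end{proof}

To compare secants with tangents we use the following result.

\begin{proposition}[Kurdyka--Parusi\'nski \cite{KP}]\label{quasiconvex}
Let $(A_\lambda)$ be a family of subsets of $\R^n$ which is semialgebraic, or more generally definable in an o-minimal structure. There are constants $\mu,M$ such that every $A_\lambda$ is a union of at most $\mu$ subsets, in each of which any two points $x,x'$ can be joined by a piecewise $C^1$ arc of length at most $M|x-x'|$.
\end{proposition}

\begin{lemma}\label{secant}
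There is $C_0\ge1$, independent of $j$ and $\pi$, with the following property. If $X_j$ is regular, $0<\eta\le1$, and $x_1,\ldots,x_m\in X_j$ with $m>C_0\eta^{-n^2}$, then for some $i<i'$
\[
|\Pi_j(x_i)(x_{i'}-x_i)|\le C_0\,\eta\,|x_{i'}-x_i|.
\]
\end{lemma}

\begin{proof}
Apply Proposition \ref{quasiconvex} to the sets
\[
\{x\in X_j:\ \Delta_j(x)\ne0,\ |\Pi_j(x)-A|\le\eta\},
\]
with parameters $(j,\pi,A,\eta)$. The orthogonal projectors are covered by at most $(3\sqrt n/\eta)^{n^2}$ balls of radius $\eta$. So a regular $X_j$ is covered by at most $\mu(3\sqrt n/\eta)^{n^2}$ of the resulting pieces. If $C_0$ is large, two points $x_i,x_{i'}$ lie in one piece.

Let $\alpha$ be an arc joining them as in the proposition. Since $\alpha$ lies in $X_j$, we have $\Pi_j(\alpha)\alpha'=0$, and therefore $|\Pi_j(x_i)\alpha'|\le2\eta|\alpha'|$. Integration gives the claim, provided that $C_0\ge2M$.
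\end{proof}

The next definition records the situation in which the chain ends, near some point, at a manifold carrying approximate solutions.

\begin{definition}\label{certificate}
A triple $(a,\rho,\kappa)\in\R^n\times(0,1]^2$ is a \emph{certificate} if there are $j\le n$ and $\pi$ such that:
\begin{enumerate}
\item[(i)] $a\in X_j$, $|\theta_j|\le\kappa$ and $\sigma_j>0$;
\item[(ii)] neither $\Delta_j$ nor $P_{j+1}$ has a zero in $X_j\cap B(a,\rho)$;
\item[(iii)] $P_{j+1}(a)>0$ and $\Gamma_j(a)\in\G$.
\end{enumerate}
Let $\Cert$ be the set of certificates. We define $Z^*$ as the closure of
\[
\{a\in\R^n:\ (a,\rho,0)\in\overline\Cert\text{ for some }\rho>0\}.
\]
\end{definition}

Both sets are semialgebraic. A certificate remains one if $\rho$ is decreased, or $\kappa$ is increased, within $(0,1]$.

\begin{lemma}\label{existence}
$Z^*\subset Z$.
\end{lemma}

\begin{proof}
Let $(a_k,\rho_k,\kappa_k)$ be certificates converging to $(a,\rho,0)$, with $\rho>0$. As $Z$ is closed, it suffices to find a solution starting at $a$. Let $L\ge1$ bound the vectors of $F(x)$ for $|x-a|\le5$, and put $\tau:=\rho/(8L)$. We may assume that $|a_k-a|\le1$, $\rho_k\ge\rho/2$ and $2L\kappa_k\le1$.

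Fix $k$, together with the corresponding $j$ and $\pi$. By (ii), $X_j\cap B(a_k,\rho_k)$ is a closed submanifold of the ball. Let $Y$ be its connected component through $a_k$. By (ii) and (iii), $q(\Gamma_j)^2>\sigma_j>0$ on $Y$. So the connected set $\Gamma_j(Y)$ avoids the zeros of $q$ and meets $\G$, and hence it lies in $\G$. By (\ref{stability}),
\begin{equation}\label{good}
(x,\Pi_j(x),2L\kappa_k)\in\G\qquad\text{for all }x\in Y.
\end{equation}

\smallskip
\noindent\textbf{Claim.} \emph{There is a $2L$-Lipschitz $3L\kappa_k$-trajectory $\gamma_k:[0,\tau]\to Y$ with $\gamma_k(0)=a_k$.}
\smallskip

For $x\in Y$, (\ref{good}) provides $v\in F_{2L\kappa_k}(x)$ with $|\Pi_j(x)v|\le2L\kappa_k$. The vector $v-\Pi_j(x)v$ is tangent to $Y$ and has norm at most $L$. Any $C^1$ arc in $Y$ leaving $x$ with this velocity is, for a short time, a $2L$-Lipschitz $3L\kappa_k$-trajectory.

Consider all curves in $Y$ with these two properties which start at $a_k$ and are defined on an interval $[0,t]\subset[0,\tau]$, ordered by extension. They stay in the compact set $Y\cap\overline{B(a_k,\rho/4)}$, so the union of a chain extends continuously to its endpoint and gives an upper bound. By Zorn's lemma there is a maximal curve. It is defined on all of $[0,\tau]$, since otherwise we could append an arc as above. This proves the claim.

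By the Arzel\`a--Ascoli theorem, a subsequence of the $\gamma_k$ converges uniformly to a curve $\gamma$ with $\gamma(0)=a$. This curve lies in $W$ by (\ref{good}), and it satisfies the inclusion by Lemma \ref{convexity}(b).
\end{proof}

We now show that a single certificate is enough to locate a point of $Z^*$, provided that its error $\kappa$ is small compared with its radius $\rho$. Put
\[
\Omega:=\{(z,\rho,\kappa):\ (a,\rho,\kappa)\in\Cert\text{ for some }a\text{ with }|a-z|\le2\rho\},
\]
and let $D\ge1$ be an integer bounding the degrees in a quantifier-free description of $\Omega$. By compactness,
\begin{equation}\label{omega}
(z,\rho,\kappa)\in\Omega\ \text{ for all small }\kappa>0\quad\Longrightarrow\quad\dist(z,Z^*)\le2\rho.
\end{equation}

\begin{lemma}\label{gap}
For each compact $K\subset\R^n$ there is $c>0$ such that every certificate $(a,\rho,\kappa)$ with $a\in K$ and $\kappa\le c\rho^D$ satisfies $\dist(a,Z^*)\le3\rho$.
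\end{lemma}

\begin{proof}
Write the nonzero polynomials describing $\Omega$ as $\kappa^{m_i}Q_i(z,\rho,\kappa)$, $1\le i\le l$, where $Q_i(z,\rho,0)\not\equiv0$. Consider the polynomials
\[
p_i(\xi,\zeta):=Q_i(a+\rho\xi,\rho\zeta,0).
\]
The top homogeneous part of $p_i$ is that of $Q_i(\cdot,\cdot,0)$ multiplied by $\rho^{\deg p_i}$. So the coefficient vector of $p_i$ has norm at least a fixed positive multiple of $\rho^D$.

On $l$-tuples of polynomials of degree at most $D$ and norm one, the function
\[
(p_1,\ldots,p_l)\longmapsto\max_{|\xi|\le1,\ 1/2\le\zeta\le1}\ \min_i|p_i(\xi,\zeta)|
\]
is continuous and positive, so it has a positive minimum. We apply this to the normalized $p_i$. It gives $c_1>0$, independent of $a$ and $\rho$, and a point $(z,\rho')$ such that
\[
|z-a|\le\rho,\qquad \rho/2\le\rho'\le\rho,\qquad |Q_i(z,\rho',0)|\ge c_1\rho^D\quad\text{for all }i.
\]

There is also $C>0$, depending on $K$, such that $|Q_i(z,\rho',\kappa')-Q_i(z,\rho',0)|\le C\kappa'$ for $0\le\kappa'\le1$. Take $c:=c_1/(2C)$. Then all the polynomials describing $\Omega$ have constant sign on the segment $\{(z,\rho',\kappa'):0<\kappa'\le\kappa\}$. The endpoint $(z,\rho',\kappa)$ belongs to $\Omega$, because $(a,\rho',\kappa)\in\Cert$ and $|a-z|\le2\rho'$. Hence the whole segment does, and (\ref{omega}) gives $\dist(a,Z^*)\le\rho+2\rho'\le3\rho$.
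\end{proof}

\subsection{A solvability criterion}

Set
\begin{equation}\label{exponent}
\nu:=8D(n^2+3),\qquad N:=\nu^{\,n+1}.
\end{equation}
The following lemma is the main step. If a trajectory is near $W$ and $X_j$ but far from $Z^*$, we can choose $X_{j+1}$ so that it is near $X_{j+1}$ at most of these times.

\begin{lemma}\label{descent}
For each compact $K\subset\R^n$ there is $r_*\in(0,1)$ with the following property. Let $0<\eps\le r\le r_*$, let $\gamma:[0,T]\to K$ be an $\eps$-trajectory, and let $X_j$ be regular, with $j\le n$. Let $E\subset[0,T]$ be a measurable set such that, for $t\in E$,
\[
\dist(\gamma(t),W)\le r,\qquad\dist(\gamma(t),X_j)\le r,\qquad\dist(\gamma(t),Z^*)>r^{1/\nu}.
\]
Then $\theta_j$ and $\sigma_j$ can be chosen so that $X_{j+1}$ is regular and
\[
\meas\{t\in E:\ \dist(\gamma(t),X_{j+1})>r^{1/\nu}\}\le\frac{1+T}{n+1}\,r^{1/\nu}.
\]
\end{lemma}

\begin{proof}
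Let $L\ge1$ bound the vectors of $F(x)$ for $\dist(x,K)\le2$, so that $\gamma$ is $(L+1)$-Lipschitz. Constants, including those in $O(\cdot)$, are independent of $\gamma,T,E,\eps,r$ and $\pi$. We decrease $r_*$ as needed. Put
\[
\eta:=r^{1/(n^2+3)},\qquad h:=\eta^{n^2+2},\qquad\kappa:=\eta^{1/2},\qquad\rho:=\eta^{1/(4D)}.
\]
Thus $r=\eta h$, $\kappa=\rho^{2D}$ and $r^{1/\nu}=\rho^{1/2}$.

Divide $[0,T]$ into at most $1+T/\eta$ intervals of length at most $\eta$. For each interval $I$, choose a maximal subset of $E\cap I$ whose points are at mutual distances at least $h$. Call $I$ \emph{crowded} if this subset has more than $C_0\eta^{-n^2}$ elements. If $I$ is not crowded, then $\meas(E\cap I)\le2hC_0\eta^{-n^2}=2C_0\eta^2$. So the part of $E$ outside the crowded intervals has measure at most
\[
2C_0\,\eta\,(1+T)\le\frac{1+T}{n+1}\,\rho^{1/2}.
\]
It remains to make $X_{j+1}$ pass within $\rho^{1/2}$ of every point of $\gamma(I)$, for each crowded $I$.

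\smallskip
\noindent\textbf{Claim.} \emph{There is a constant $C_1$ such that, for each crowded $I$, some $a_I\in X_j$ satisfies $|\gamma-a_I|\le C_1\eta$ on $I$ and $(a_I,\Pi_j(a_I),C_1\eta)\in\G$.}
\smallskip

For each of the chosen times $t\in I$, pick a point of $X_j$ within $r$ of $\gamma(t)$. By Lemma \ref{secant}, there are two such times $t<t'$ whose points $a,b$ satisfy $|\Pi_j(a)(b-a)|\le C_0\eta|b-a|$. Put $a_I:=a$ and $u:=\frac{\gamma(t')-\gamma(t)}{t'-t}$. Then $|u|\le L+1$ and
\[
\Big|u-\frac{b-a}{t'-t}\Big|\le\frac{2r}{h}=2\eta,
\]
so $|\Pi_j(a)u|=O(\eta)$. On $I$ we have $|\gamma-a|\le r+(L+1)\eta$. By Lemma \ref{convexity}(a), there is $v\in F_{O(\eta)}(a)$ with $|v-u|\le\eps$, and therefore $|\Pi_j(a)v|=O(\eta)$. Finally, $\dist(a,W)\le2r$. This proves the claim.

\smallskip
For small $r_*$ we have $\kappa/2-\eta\ge(C_1+L)\eta$. By (\ref{stability}), every $\theta_j$ in the ball of radius $\eta$ around $(0,0,\kappa/2)$ satisfies $|\theta_j|\le\kappa$ and $\Gamma_j(a_I)\in\G$ for all crowded $I$. There are finitely many such $I$, and the zero set of $q$ is nowhere dense. So we can choose $\theta_j$ in this ball with all $q(\Gamma_j(a_I))\ne0$. By Lemma \ref{sard}, we can then choose $\sigma_j>0$, smaller than all the $q(\Gamma_j(a_I))^2$, such that $X_{j+1}$ is regular.

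Suppose that $X_{j+1}$ does not meet $B(a_I,\rho)$ for some crowded $I$. Then $(a_I,\rho,\kappa)$ is a certificate. Apply Lemma \ref{gap} to the closed $1$-neighborhood of $K$. Since $\kappa=\rho^{2D}\le c\rho^D$, we obtain $\dist(a_I,Z^*)\le3\rho$. For $t\in E\cap I$ this gives
\[
\dist(\gamma(t),Z^*)\le3\rho+C_1\eta\le\rho^{1/2},
\]
contrary to the hypothesis. Hence $X_{j+1}$ meets each ball $B(a_I,\rho)$, and every point of $\gamma(I)$ lies within $\rho+C_1\eta\le\rho^{1/2}$ of $X_{j+1}$.
\end{proof}

\begin{theorem}\label{criterion}
We have $Z=Z^*$, and the conclusion (\ref{ineq}) of Theorem \ref{main} holds with the exponent $N$ defined in (\ref{exponent}). Moreover,
\begin{equation}\label{sentence}
\Sigma\text{ has a solution}\iff\exists\,z,\rho\ \ \forall\kappa\in(0,1]:\ (z,\rho,\kappa)\in\Omega.
\end{equation}
\end{theorem}

\begin{proof}
Take $\eps_0:=r_*^N$. Let $\gamma:[0,T]\to K$ be an $\eps$-trajectory with $0<\eps\le\eps_0$, and put $r_j:=\eps^{1/\nu^j}$. Then
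\[
\eps=r_0<r_1<\cdots<r_{n+1}=\eps^{1/N}\le r_*.
\]
Let $E_0$ be the set in (\ref{ineq}), with $Z^*$ in place of $Z$. Starting from $X_0=\R^n$, apply Lemma \ref{descent} successively for $j=0,\ldots,n$, with $r=r_j$ and $E=E_j$, and define
\[
E_{j+1}:=\{t\in E_j:\ \dist(\gamma(t),X_{j+1})\le r_{j+1}\}.
\]
The regular set $X_{n+1}$ is empty, hence so is $E_{n+1}$. Therefore
\[
\meas E_0=\sum_{j=0}^n\meas(E_j\setminus E_{j+1})\le(1+T)\,\eps^{1/N}.
\]

If $\gamma$ is a solution of $\Sigma$, this estimate applies for all small $\eps$. It shows that $\gamma(t)\in Z^*$ for almost all $t$, and thus for all $t$, since $Z^*$ is closed. So $Z\subset Z^*$, and Lemma \ref{existence} gives equality. This proves (\ref{ineq}).

The right side of (\ref{sentence}) implies $Z^*\ne\emptyset$ by (\ref{omega}). Conversely, if $(a,\rho,0)\in\overline\Cert$ with $\rho>0$, then $(a,\rho/2,\kappa)\in\Omega$ for all $\kappa\in(0,1]$.
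\end{proof}

\begin{corollary}\label{contact}
Suppose that $\Sigma$ has no solution. If $\gamma:[0,T]\to\R^n$ is absolutely continuous and $\gamma'\in F(\gamma)$ almost everywhere, then the set of contact times $\gamma^{-1}(W)$ has upper Minkowski dimension at most $1-1/N$.
\end{corollary}

\begin{proof}
Let $L>0$ be a Lipschitz constant of $\gamma$. Since $Z=\emptyset$, the $(\eps/L)$-neighborhood of $\gamma^{-1}(W)$ in $[0,T]$ is contained in the set in (\ref{ineq}). Its measure is therefore $O(\eps^{1/N})$.
\end{proof}

\subsection{The subanalytic case}\label{sec:subanalytic}

The same argument applies to real analytic control systems, if no bound on the exponent is required.

\begin{proposition}\label{subanalytic}
Let $F$ and $W$ be compact subanalytic sets, with all $F(y)$ convex. Then $Z$ is subanalytic, and the conclusions of Theorem \ref{main} and Corollary \ref{contact} hold for some integer $N$.
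\end{proposition}

\begin{proof}
We work in the o-minimal structure of globally subanalytic sets. Take for $q$ a definable $C^{n+1}$ function whose zero set is the boundary of $\G$; every closed definable set is such a zero set by \cite{DM}. This boundary is nowhere dense.

Define $\Pi_j(x)$ as the normal projector at those points $x$ near which $X_j$ is a $C^1$ submanifold. Let $X_{j+1}$ be the set of such points where $q(\Gamma_j)^2=\sigma_j$. These sets form definable families. Call $X_j$ regular if it is a closed $C^{n+2-j}$ submanifold of codimension $j$. In Definition \ref{certificate}, replace $P_{j+1}$ by $q(\Gamma_j)^2-\sigma_j$, and replace the condition on $\Delta_j$ by the requirement that $X_j\cap B(a,\rho)$ is a closed $C^1$ submanifold of the ball.

Lemma \ref{sard} holds because a definable $C^1$ function has finitely many critical values. Lemmas \ref{secant} and \ref{existence} keep their proofs. To obtain Lemma \ref{gap}, consider the closure of the set of certificates with $a\in K$. On this compact set, $\min\{\rho,\dist(a,Z^*)\}$ vanishes wherever $\kappa$ does. The classical \L ojasiewicz inequality gives
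\[
\min\{\rho,\dist(a,Z^*)\}^D\le C\kappa
\]
for some $D$ and $C$, and we take $c:=1/(2C)$. Since $W$ is compact, $\Cert$ is bounded, so $D$ can be chosen independently of $K$. The proofs of Lemma \ref{descent}, Theorem \ref{criterion} and Corollary \ref{contact} now apply unchanged.
\end{proof}

\section{Quantitative aspects}\label{sec:quantitative}

\subsection{Tools from effective real algebraic geometry}

We use Renegar's results \cite[Part I, Theorems 1.1 and 1.2]{Ren} in the following form.

\begin{proposition}\label{qe}
Consider a prenex formula with at most four quantifier blocks, of sizes $k_1,\ldots,k_\omega$, and with $\ell$ free variables. Suppose that it involves $s$ real polynomials of degree at most $d$, where $d\ge2$, and put $k:=k_1\cdots k_\omega$. Then it is equivalent to a quantifier-free formula involving $(sd)^{O((\ell+1)k)}$ polynomials of degree $(sd)^{O(k)}$.

If the coefficients are integers of bit length at most $\tau$, this formula can be computed (or the sentence decided, when $\ell=0$) with $\tau^{O(1)}(sd)^{O((\ell+1)k)}$ processors, in parallel time polynomial in $\ell$, $k$, $\log(sd\tau)$ and the length of the Boolean part of the input.
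\end{proposition}

\begin{lemma}\label{degrees}
Let $F$ and $W$ be as in Theorem \ref{main}. We can choose the descriptions of $\G$ and $\Omega$ so that
\[
e\le(nsd)^{O(n^4)},\qquad\deg P_j\le(nsd)^{O(n^5)},\qquad D\le(nsd)^{O(n^9)}.
\]
\end{lemma}

\begin{proof}
A point $(y,A,\kappa)$ lies in $\G$ if and only if there are $w\in W$, pairs $(x_i,v_i)\in F$ and numbers $\lambda_i\ge0$, for $0\le i\le n$, such that
\[
|w-y|\le\kappa,\qquad|x_i-y|\le\kappa,\qquad\sum_i\lambda_i=1,\qquad\Big|A\sum_i\lambda_iv_i\Big|\le\kappa.
\]
This existential formula has $O(n^2)$ free and quantified variables, and $O(ns)$ polynomials of degree at most $\max\{d,6\}$. Proposition \ref{qe} gives the bound on $e$.

Let $\delta_j\ge1$ bound the total degrees of $P_1,\ldots,P_j$ in $(\by,\pi)$. The polynomial $\Delta_j$ and the entries of $\Delta_j\Gamma_j$ have degree at most $2n\delta_j+1$. Hence
\[
\deg P_{j+1}\le2e(2n\delta_j+1)\le6ne\,\delta_j,
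\]
and all the $P_j$ have degree at most $(6ne)^{n+1}$.

Finally, $\Omega$ is the union of $n+1$ sets $\Omega_j$, one for each value of $j$ in Definition \ref{certificate}. We express $\Gamma_j(a)\in\G$ by the formula above, using an auxiliary matrix variable for $\Pi_j(a)$. Then $\Omega_j$ is defined by an existential block of $O(n^3)$ variables, followed by a universal block of $n$ variables for condition (ii). The formula has $O(ns+n^2)$ polynomials of degree $(nsd)^{O(n^5)}$. Proposition \ref{qe}, with $k=O(n^4)$, gives the bound on $D$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Theorem \ref{criterion} and Lemma \ref{degrees}, we can take $N=(8D(n^2+3))^{n+1}\le(nsd)^{O(n^{10})}$.
\end{proof}

\subsection{A decision method in polynomial space}

The next statement requires no convexity, closedness or boundedness.

\begin{theorem}\label{decision}
The following problem is in \textup{PSPACE}. Given a Boolean combination $\Phi(\by,\by')$ of polynomial equations and inequalities with integer coefficients, decide whether some absolutely continuous curve, on an interval of positive length, satisfies $\Phi$ almost everywhere. The answer is the same for analytic curves.
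\end{theorem}

\begin{proof}
The last assertion follows from Proposition \ref{analytic}. Along an analytic curve, the polynomials $p_i$ of $\Phi$ have constant signs on some subinterval. We run through the sign vectors that make $\Phi$ true, reusing space, and replace each condition $\pm p_i>0$ by $\pm p_iz_i^2=1$, with a new unknown $z_i$. By Section \ref{sec:implicit}, it remains to decide the solvability of a system $\Sigma_\bff$. Its size is polynomial in the length $\lambda$ of the input. From now on $n$ denotes its dimension.

We proceed in three stages:
\begin{enumerate}
\item compute $q$ by quantifier elimination and multiplication;
\item compute $P_1,\ldots,P_{n+1}$ from Definition \ref{chain};
\item for each $j\le n$, decide the sentence in (\ref{sentence}) with $\Omega_j$ in place of $\Omega$.
\end{enumerate}
Membership in $\Omega_j$ is preserved when $\kappa$ increases in $(0,1]$. So the sentence in (\ref{sentence}) is true if and only if one of those in the third stage is true. Each of them has four quantifier blocks.

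By Lemma \ref{degrees}, all polynomials involved have $\lambda^{O(1)}$ variables and degree $2^{\lambda^{O(1)}}$. The coefficients of $q$ have bit length $2^{\lambda^{O(1)}}$, and each of the $n+1$ steps of the second stage multiplies the bit length by at most such a factor. Thus all the data have size $2^{\lambda^{O(1)}}$.

Each step consists of derivatives, determinants and substitutions. These reduce to sums and products of exponentially many polynomials of exponential size, which can be performed in parallel time $\lambda^{O(1)}$. Together with Proposition \ref{qe}, this gives uniform circuits of size $2^{\lambda^{O(1)}}$ and depth $\lambda^{O(1)}$ for the whole computation. Such circuits can be evaluated in polynomial space \cite{Bor}.
\end{proof}

\subsection{An effective real differential Nullstellensatz}

For $\bff\subset\R[\by,\by']$, let $\bff^{[k]}$ be the set of total derivatives of order at most $k$ of the elements of $\bff$. We regard them as polynomials in the independent variables $\by,\by',\ldots,\by^{(k+1)}$.

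\begin{theorem}\label{nullstellensatz}
Let $\bff=f_1,\ldots,f_s\in\R[\by,\by']$ have degree at most $d$, where $d\ge2$. There is $N\le(nd)^{O(n^{10})}$ such that, for any $\bg=g_1,\ldots,g_r\in\R[\by,\by']$, the following are equivalent:
\begin{enumerate}
\item[(a)] the differential system $\bff=0$, $\bg>0$ has no real analytic solution;
\item[(b)] the polynomial system $\bff^{[N]}=0$, $\bg>0$ has no solution in $\R^{n(N+2)}$;
\item[(c)] there are an integer $m\ge0$ and sums of squares $S_\alpha\in\R[\by,\ldots,\by^{(N+1)}]$ such that
\[
(g_1\cdots g_r)^{2m}+\sum_{\alpha\in\{0,1\}^r}S_\alpha\,g_1^{\alpha_1}\cdots g_r^{\alpha_r}\ \in\ \big(\bff^{[N]}\big).
\]
\end{enumerate}
In particular, $\bff=0$ has no real solution if and only if $-1$ is a sum of squares modulo the ideal $(\bff^{[N]})$.
\end{theorem}

\begin{proof}
The system $\Sigma_\bff$ has dimension $2n+2$ and is described by $O(n)$ polynomials of degree at most $2d$. Let $N$ be its exponent in Theorem \ref{main}.

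The equivalence of (b) and (c) is the Positivstellensatz \cite[Theorem 4.4.2]{BCR}. The jet of an analytic solution solves the polynomial system, so (b) implies (a).

Suppose that (b) fails. Then there is a real polynomial curve $\beta$ with
\[
\bff(\beta(t),\beta'(t))=O(t^{N+1}),\qquad\bg(\beta(0),\beta'(0))>0.
\]
For a large constant $R$, the curve $\gamma:=(\beta,\beta',\varphi(\beta,\beta'),R)$ satisfies $\gamma'\in F(\gamma)$ on $[0,1]$. Moreover, $\dist(\gamma(t),W)=\varphi(\beta(t),\beta'(t))=O(t^{2N+2})$.

Let $T>0$ be small and put $\eps:=(T/2)^N$. Then $\dist(\gamma,W)\le\eps$ on all of $[0,T]$, while $(1+T)\eps^{1/N}<T$. By Theorem \ref{main} with $K=\gamma([0,1])$, some $t\in[0,T]$ satisfies $\dist(\gamma(t),Z)\le T/2$. Letting $T\to0$, we get $\gamma(0)\in Z$.

By Section \ref{sec:implicit}, there are analytic solutions of $\bff=0$ whose first order jet at the origin is arbitrarily close to $(\beta(0),\beta'(0))$. Those which are close enough satisfy $\bg>0$ near the origin. So (a) fails.
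\end{proof}

\begin{remark}
The order $N$ does not depend on $\bg$, and its bound does not depend on $s$. The second system in Example \ref{examples} shows that $N\ge1+d+\cdots+d^{n-1}$ may be necessary. Systems with constant complex coefficients are covered as well, by separating real and imaginary parts.
\end{remark}

\begin{corollary}\label{codf}
The existential theory of closed ordered differential fields is in \textup{PSPACE}.
\end{corollary}

\begin{proof}
This theory is the model completion of the theory of ordered differential fields \cite{Sin}. So an existential sentence belongs to it if and only if the sentence holds in some ordered differential field. After introducing an unknown for each subterm, we may write the sentence as $\exists\by\,\Phi(\by,\by')$, with $\Phi$ as in Theorem \ref{decision}. It suffices to show that it holds in some ordered differential field exactly when $\Phi$ has an analytic solution.

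An analytic solution gives a solution in $\R((t))$, ordered so that $t$ is a positive infinitesimal. Conversely, a solution in an ordered differential field satisfies a sign condition $\bff=0$, $\bg>0$ which implies $\Phi$. Together with its derivatives, it solves $\bff^{[N]}=0$, $\bg>0$ in that field. By the Tarski--Seidenberg principle this polynomial system has a real solution, and Theorem \ref{nullstellensatz} gives an analytic solution of $\Phi$.
\end{proof}

\end{document}
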